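\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{dref}{Definition}[section]
\newtheorem{theo}[dref]{Theorem}
\newtheorem{prop}[dref]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Transverse stability of dispersive shock waves]{Complex geometric optics solutions on a one-dimensional background and transverse stability of dispersive shock waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirac system of the defocusing Davey-Stewartson II equation is studied for potentials that are smooth, compactly supported perturbations of a bounded function of one variable. The background is assumed to have absolutely continuous spectrum in an $L^p$ sense, and the perturbation may have any size. It is shown that there are no exceptional points, and that the d-bar problem in the spectral parameter is solvable uniformly in space and time. As a consequence, the perturbed solution is global and converges uniformly in the plane to the unperturbed one, with no shift of phase. The result applies to the dispersive shock waves and rarefaction waves generated by steps without solitons, and to all smooth periodic solutions of the defocusing nonlinear Schr\"odinger equation, in any direction of propagation.
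\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study non-decaying solutions of the defocusing Davey-Stewartson (DS) II equation
\begin{equation}\label{DS}
iq_t+\Box q+2Vq=0,\qquad \Delta V+\Box|q|^2=0,
\end{equation}
where $q$ is complex, $V$ is real, $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$ and
\[
\Box=2(\kappa\partial^2+\bar\kappa\db^2)=\kappa_1(\partial_x^2-\partial_y^2)+2\kappa_2\partial_x\partial_y,\qquad \kappa=\kappa_1+i\kappa_2,\quad|\kappa|=1 .
\]
The usual equation has $\kappa=1$. The other values of $\kappa$ arise by rotating the plane, so that a wave travelling in any direction may be taken independent of $y$. Such waves are the pairs $q_0(x,t)$, $V_0=-\kappa_1|q_0|^2$, where $q_0$ solves the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
i\partial_tq_0+\kappa_1(\partial_x^2q_0-2|q_0|^2q_0)=0 .
\end{equation}
Equation (\ref{DS}) is integrated by means of the Dirac system
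\begin{equation}\label{Dirac}
\db\psi_1=\tfrac12q\psi_2,\qquad \partial\psi_2=\tfrac12\bar q\psi_1
\end{equation}
and its complex geometric optics (CGO) solutions.

For decaying potentials this method goes back to \cite{FA,BC}. Large data were treated in $H^{1,1}$ by Perry \cite{Pe} and in $L^2$ by Nachman, Regev and Tataru \cite{NRT}, and all these solutions disperse. Klein, Sj\"ostrand and Stoilov \cite{KSS} described the CGO solutions for large values of the spectral parameter, in particular for characteristic functions. One of their motivations was the Gurevich-Pitaevskii problem \cite{GP} for DS II, that is, the description of the dispersive shock waves (DSWs) issuing from a step. A basic question there is whether a planar DSW survives in two dimensions at all. We answer it for localized perturbations of arbitrary size.

\subsection{One-dimensional waves in the plane}
For (\ref{NLS}), a step resolves into rarefaction waves and DSWs, the latter being modulated periodic waves, see \cite{Je,WY,FLQ}. In the two-dimensional NLS equation these structures are transversally unstable \cite{HI}. For defocusing DS II, Biondini, Chernyavsky, Lin and Ringland \cite{BCLR} recently found that the periodic travelling waves are stable, on the basis of modulation theory and numerical computations. We know of no proof of nonlinear stability for these waves or for DSWs.

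The closest rigorous results concern line solitons of the KP-II equation. Mizumachi \cite{Mi} proved their stability under small perturbations, up to a modulation of speed and phase. Inverse scattering on a one-dimensional background was developed for the KP equations by Boiti, Pempinelli, Pogrebkov and Prinari \cite{BP1,BP2}, and we follow them in starting from a Green function of the background. Interactions of lumps with a line soliton in focusing DS II were constructed in \cite{FPS}. In one space dimension, a localized perturbation generally changes the phase of a periodic wave forever; see \cite{KT} for the Toda lattice. We shall see that this does not happen for (\ref{DS}).

\subsection{Main results}\label{main}
Write $\la=E+i\eta$, $\jb\la=(1+|\la|^2)^{1/2}$ and $F^*(\la)=\overline{F(\bar\la)}$. For $\eta\ne0$, the system
\begin{equation}\label{ZS}
\partial_xf_1=i\la f_1+q_0f_2,\qquad \partial_xf_2=\bar q_0f_1-i\la f_2
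\end{equation}
at $t=0$ has a unique solution with $f_1(0)=1$ that is square integrable near $x=(\sgn\eta)\infty$. This is the \emph{Weyl solution}. Put
\[
s_0(\la)=f_2(0,\la),\qquad R_0=(1-s_0s_0^*)^{-1}.
\]
We make two assumptions on the solution $q_0$ of (\ref{NLS}).
\begin{itemize}
\item[(H1)] $q_0$ is smooth and bounded on $\R^2$, and each of its derivatives is bounded on $\R\times[-T,T]$ for every $T$.
\item[(H2)] For some $p\in\,]1,\infty[$ and some $N_0\geq2$,
\[
\sup_{\eta\neq0}\int_\R|R_0(E+i\eta)|^p\jb E^{-N_0}\,dE<\infty .
\]
\end{itemize}
The real part of $2R_0-1$ is the Poisson integral of the spectral measure of the self-adjoint problem (\ref{ZS}). Thus (H2) requires this measure to be absolutely continuous, with a density locally in $L^p$. No asymptotics of $q_0$ in $x$ or $t$ are assumed.

\medskip
\paragraph{\underline{\it 1.\ CGO solutions on the background}}\ \\
{\it Let $q=q_0(\cdot,0)+u$ with $u\in C_0^\infty(\C)$. The integral equation for the CGO solutions of (\ref{Dirac}) is uniquely solvable for every $\la$, including real $\la$. The solutions satisfy a d-bar equation in $\la$, whose coefficient $b$ is a relative reflection coefficient. See Proposition \ref{direct}.}

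\medskip
\paragraph{\underline{\it 2.\ Inverting the d-bar problem}}\ \\
{\it This d-bar problem is uniquely solvable, with bounds that are uniform over all backgrounds with $|q_0|\le M$. See Proposition \ref{inverse}.}

\medskip
The kernel of the problem may become critically singular at the real axis as $t\to\infty$, and we control it by the Schwarz-Pick lemma. Uniqueness in both items is proved by counting zeros.

\medskip
\paragraph{\underline{\it 3.\ Asymptotic stability}}\ \\
{\it Assume {\rm(H1), (H2)}. For every $u\in C_0^\infty(\C)$, the solution of (\ref{DS}) with initial value $q_0(\cdot,0)+u$ is global and bounded, and
\[
\sup_{z\in\C}|q(z,t)-q_0(x,t)|\longrightarrow0,\qquad t\to\pm\infty .
\]
If $u$ is small, then $q-q_0$ is uniformly small for all times. See Theorem \ref{stab}.}

\medskip
\paragraph{\underline{\it 4.\ Steps and periodic waves}}\ \\
{\it The assumptions hold for all smooth periodic initial data. They also hold for smooth data joining two plane waves whenever (\ref{ZS}) has no eigenvalue, for instance for every monotone nonnegative step. See Proposition \ref{ex}.}

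\medskip
We prove no rate of convergence. Assumption (H2) excludes dark solitons, for which \cite{Mi} suggests that a phase shift persists. The curved step considered in \cite{KSS}, the characteristic function of a disk, is not treated here.

\subsection{Outline of the paper}
Section \ref{We} collects estimates for the Weyl solutions. The direct problem is solved in Section \ref{di} and the d-bar problem in Section \ref{in}. Section \ref{ap} contains the proof of the stability theorem, and Section \ref{exs} verifies the assumptions in the examples.

\section{The Weyl solutions of the background}\label{We}
Put $\eta_*=\min(1,|\eta|)$, $\sigma_3=\mathrm{diag}(1,-1)$ and
\[
Q=\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix},\qquad \cC\begin{pmatrix}v_1\\v_2\end{pmatrix}=\begin{pmatrix}\bar v_2\\ \bar v_1\end{pmatrix},
\]
and define $Q_0$, $Q_u$ from $q_0$, $u$ in the same way. The system (\ref{Dirac}) reads
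\[
(\partial_x+i\sigma_3\partial_y-Q)\Psi=0,
\]
and this operator commutes with $\cC$.

We shall use the similarity principle of Bers and Vekua \cite{Ve}. A continuous function $w$ that satisfies $|\db w|\le C|w|$ locally in a domain either vanishes identically or has isolated zeros of positive index. The winding number of $w$ along a positively oriented circle $\Gamma$ is denoted by $\wind(w,\Gamma)$.

Equation (\ref{NLS}) is the compatibility condition of $f_x=Uf$, $f_t=\kappa_1Wf$, where
\[
U=i\la\sigma_3+Q_0,\quad W=-2i\la^2\sigma_3-2\la Q_0+W_0,\quad W_0=i\sigma_3(\partial_xQ_0-Q_0^2).
\]
Let $f(x,t,\la)$ be the solution that equals the Weyl solution at $t=0$. It is holomorphic in $\la\in\C\setminus\R$. Since $W$ is bounded in $x$, it remains square integrable at the same end for all $t$. The identity $(|f_1|^2-|f_2|^2)_x=-2\eta|f|^2$ then shows that $s=f_2/f_1$ satisfies $|s|<1$. We set
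\[
\Psi^0=e^{-\la y+2\kappa_2\la^2t}f=e^{\Theta}\begin{pmatrix}1\\s\end{pmatrix},\qquad R=\frac1{1-ss^*},
\]
with $\Theta=0$ at $z=t=0$. Then $\Psi^0$ solves (\ref{Dirac}) for $q_0$, and
\begin{equation}\label{Ric}
s_x=\bar q_0-2i\la s-q_0s^2 .
\end{equation}
Let $M=\sup|q_0|$. By (\ref{Ric}), $(\sgn\eta)|s|_x\ge2|\eta||s|-M(1-|s|^2)$. The right hand side increases with $|s|$. If it were positive at some point, $|s|$ would reach $1$. Hence
\begin{equation}\label{Sch}
2|\eta||s|\le M(1-|s|^2),
\end{equation}
and consequently
\begin{equation}\label{Sch2}
|s|\le\frac M{2|\eta|},\qquad |R|\le\frac2{1-|s|^2}\le\frac C{\eta_*}.
\end{equation}

\subsection{Large $\la$}
Let $t=0$, and let $s_m$ be the sum of the first $m$ terms of the formal solution $\bar q_0/(2i\la)+\cdots$ of (\ref{Ric}). It solves (\ref{Ric}) up to an error all of whose $x$-derivatives are $\cO(|\la|^{-m})$. For large $|\la|$ we have $|s_m|\le1/4$, and $\varrho=|s-s_m|/|1-\bar s_ms|$ satisfies
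\begin{equation}\label{contr}
\begin{split}
(\sgn\eta)\varrho_x&\ge2|\eta|\varrho\,\Re\frac{1+\bar s_ms}{1-\bar s_ms}-C|\la|^{-m}\\
&\ge\tfrac23|\eta|\varrho-C|\la|^{-m}.
\end{split}
\end{equation}
As $\varrho\le1$ on the whole line, $\varrho\le C|\la|^{-m}/|\eta|$. By (\ref{Ric}), each $x$-derivative of $s-s_m$ costs at most a factor $|\la|$. Since $m$ is arbitrary, we get $\partial_x^js=\cO(1/|\la|)$ for large $\la$ in the region $|\eta|\ge|\la|^{-N}$, for any fixed $N$. In particular $R_0$ is bounded there.

For the remaining $\la$ we have $\jb\la\le C\eta_*^{-1/N}$. There we use $|\partial_x^js|\le C\jb\la^j$, which follows from (\ref{Ric}), and $|R_0|^p\le C\jb\la^{N_0}/\eta_*$, which follows from (H2) and subharmonicity. Taking $N$ large gives (\ref{sest}) below.

\subsection{The phase}
Write $\Theta=i\la z-2i\kappa\la^2t+\vartheta(x,t,\la)$. Then
\[
\vartheta_x=q_0s,\qquad\vartheta_t=\kappa_1(-i|q_0|^2-2\la q_0s+is\,\partial_xq_0).
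\]
Average the second equation against a bump function of $x$ and integrate its last term by parts. With (\ref{Ric}) and (\ref{Sch2}) this yields
\[
|\vartheta|\le C(1+|x|+|t|)(1+|\la|/|\eta|).
\]
Let $\rho=|z|+|t|$ tend to infinity along a sequence. Along a subsequence, $\Theta/\rho$ converges locally uniformly in $\C\setminus\R$. On the imaginary axis the limit equals $i\la z_\infty-2i\kappa\la^2t_\infty+\cO(1)$, with $|z_\infty|+|t_\infty|=1$. It is therefore non-constant in each half-plane, and its critical points are isolated. Away from them, an integration by parts shows that the integral of $e^{\bar\Theta-\Theta}$ against a test function tends to zero. We have obtained:

\begin{prop}\label{weyl}
The function $s(x,t,\cdot)$ satisfies (\ref{Sch}) for all $x,t$. There is $\gamma<1$ such that for all $j\geq0$ and $\epsilon>0$,
\begin{equation}\label{sest}
|\partial_x^js(x,0,\la)|\le C_{j,\epsilon}\jb\la^{-1}\eta_*^{-\epsilon},\qquad|R_0(\la)|\le C\eta_*^{-\gamma}.
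\end{equation}
As $|z|+|t|\to\infty$, $e^{\bar\Theta-\Theta}\to0$ weak-$*$ in $L^\infty(\C_\la)$.
\end{prop}

\section{CGO solutions for the perturbed potential}\label{di}
In this section $t=0$, $u\in C_0^\infty(\C)$, and $D$ is an arbitrary closed disk containing the support of $u$.

\subsection{The Green function}
The function $f^\dagger(x,\la)=\cC f(x,\bar\la)$ solves (\ref{ZS}) and decays at the end opposite to that of $f$. We have $\det(f,f^\dagger)=1/R_0$. For non-real $\mu$, define matrices $P$, $P^\dagger$ by
\begin{align*}
P(x,x';\mu)v&=R_0(\mu)\det\big(v,f^\dagger(x',\mu)\big)f(x,\mu),\\
P^\dagger(x,x';\mu)v&=R_0(\mu)\det\big(f(x',\mu),v\big)f^\dagger(x,\mu).
\end{align*}
Then $P^\dagger(\mu)=\cC P(\bar\mu)\cC$. The sum $\Phi=P+P^\dagger$ is the fundamental matrix of (\ref{ZS}). It is entire in $\mu$, and bounded for $|\Im\mu|\le1$ and bounded $x,x'$.

For $\la\in\C$ and $\pm=\sgn(x-x')$ put
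\begin{equation}\label{G}
\begin{split}
H_\la(z,z')&=\frac1{2\pi}\int_\eta^{\pm\infty}e^{-(E+i\tau)(y-y')}P(x,x';E+i\tau)\,d\tau,\\
G_\la&=H_\la+\cC H_\la\cC .
\end{split}
\end{equation}
The integral converges at $\tau=0$ by (\ref{sest}). For $\eta\ne0$ we can combine the two terms:
\begin{equation}\label{G2}
G_\la(z,z')=\frac1{2\pi}\int_\R e^{-(E+i\tau)(y-y')}g(x,x';\tau)\,d\tau .
\end{equation}
For $|\tau|>|\eta|$, $g$ is the decaying Green function of $\partial_x-U(E+i\tau)$. For $|\tau|<|\eta|$, it is $-1_{x<x'}\Phi$ if $\eta>0$ and $1_{x>x'}\Phi$ if $\eta<0$.

Fourier inversion in $y$ shows that $G_\la$ is a right inverse of $\partial_x+i\sigma_3\partial_y-Q_0$ on compactly supported functions. It commutes with $\cC$. From (\ref{G2}) and Cauchy's theorem we also get, for $\eta\neq0$,
\begin{align}
G_\la-G_{\bar\la}&=-\frac1{2\pi}\int_{-\eta}^\eta e^{-(E+i\tau)(y-y')}\Phi(x,x';E+i\tau)\,d\tau,\label{jump}\\
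\db_\la G_\la&=\frac1{2\pi i}e^{-\bar\la(y-y')}P^\dagger(x,x';\bar\la).\label{dG}
\end{align}

Let $n=e^{-i\la x}f=(1,s)^T\exp\int_0^xq_0s\,dx$, and let $e_1=(1,0)^T$, $I_1=\mathrm{diag}(1,0)$. On bounded sets of $x$, the vector $n$ is bounded. By (\ref{sest}), $n-e_1$ and its derivatives are $\cO(\jb\la^{-1}\eta_*^{-\epsilon})$. Since $R_0-1=R_0s_0s_0^*$, the matrix
\[
\widetilde P=e^{-i\mu(x-x')}P-I_1,\qquad\mu=E+i\tau,
\]
and its derivatives in $x,x'$ are $\cO(\jb\mu^{-1}\tau_*^{-\gamma'})$ for some $\gamma'<1$. With $\zeta=z-z'$ we have
\[
e^{-i\la\zeta}H_\la=\frac{I_1}{2\pi\zeta}+r_\la,\qquad r_\la=\frac1{2\pi}\int_\eta^{\pm\infty}e^{-(\tau-\eta)\zeta}\widetilde P\,d\tau .
\]
The last exponential has modulus $e^{-|\tau-\eta||x-x'|}$. Hence, for every multiindex $\alpha$,
\begin{equation}\label{rest}
\sup_{z\in D}\int_D|(\nabla_z+\nabla_{z'})^\alpha r_\la|\,d^2z'\le C_\alpha\int_\R\frac{d\tau}{\jb{\tau-\eta}\jb{E+i\tau}\tau_*^{\gamma'}} .
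\end{equation}
The right hand side is bounded and tends to $0$ as $|\la|\to\infty$.

We define the CGO solutions by
\begin{equation}\label{CGO}
\Psi=\Psi^0+G_\la Q_u\Psi .
\end{equation}
For $m=e^{-i\la z}\Psi$ this reads $m=n+K_\la m$. The kernel of $K_\la$ is continuous off $\{x=x'\}$, with an integrable singularity there. So $K_\la$ is compact on $C(D)^2$, and by dominated convergence it is norm continuous in $\la\in\C$, also across the real axis.

By (\ref{rest}), $K_\la$ differs by $o(1)$, as $|\la|\to\infty$, from the operator with kernel
\[
\mathrm{diag}\Big(\frac1{2\pi\zeta},\frac{e^{-2i\Re(\la\zeta)}}{2\pi\bar\zeta}\Big)Q_u(z').
\]
As in \cite{KSS}, the square of this operator tends to zero. To see it, approximate $1/\zeta$ in $L^1_{\rm loc}$ by smooth functions and apply the Riemann-Lebesgue lemma in the intermediate variable. The same argument applies to $K_\la e_1$. Thus
\begin{equation}\label{K2}
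\|K_\la^2\|\to0,\qquad\|K_\la e_1\|\to0,\qquad|\la|\to\infty .
\end{equation}

\subsection{Absence of exceptional points}
Let $\la\in\C$ and $F=\cC F\in C_0^\infty$, so that $G_\la F=(w,\bar w)^T$. Let $\Gamma$ be a circle enclosing the support of $F$, on which $w\ne0$. We claim that
\begin{equation}\label{w1}
\wind(w,\Gamma)\le-1 .
\end{equation}

The winding number is stable under uniform convergence, so we may assume $\eta\ne0$. We may also replace $q_0$ by $\chi(x/L)q_0$, with a smooth cutoff $\chi$ and $L$ large. Indeed, (\ref{G2}) involves the Weyl solutions only for $|\tau|\ge|\eta|$, where they converge as $L\to\infty$ and satisfy (\ref{Sch2}).

Now $q_0$ has compact support, and outside this support the solutions of (\ref{ZS}) are exponentials. Let $\eta>0$; the other case is symmetric. For large positive $x$, only the modes $|\tau|>\eta$ contribute to $G_\la F$, and they decay at least like $e^{-\eta x}$. For large negative $x$, all modes grow at most like $e^{\eta|x|}$. The Fourier transform of $e^{Ey}F$ in $y$ is rapidly decreasing. Therefore $e^{-i\la z}w$ is bounded on $\C$, and it tends to $0$ as $y\to\infty$ for fixed $x$. Moreover $|\psi_1^0|\asymp|e^{i\la z}|$ and $\sup_x|s|<1$.

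Following Bers, write $w=\alpha\psi^0_1+\bar\alpha\bar\psi_2^0$. Outside the support of $F$,
\[
\psi_1^0\,\db\alpha+\bar\psi_2^0\,\overline{\partial\alpha}=0,
\]
so $\alpha$ is a bounded quasiregular function there. By the Stoilow factorization \cite[Theorem 5.5.1]{AIM}, $\alpha=h\circ\varphi$, with $\varphi$ an orientation preserving homeomorphism of $\C$ and $h$ holomorphic. The function $h$ is bounded near $\infty$, and its limit there is $0$. Hence $\wind(\alpha,\Gamma)\le-1$. Since $\Re(w/\alpha\psi_1^0)>0$ on $\Gamma$ and $\psi_1^0$ has no zeros, (\ref{w1}) follows.

Suppose that $1-K_\la$ is not injective. Then $\phi=G_\la Q_u\phi$ has a nonzero solution, which we may take of the form $\phi=\cC\phi=(w,\bar w)^T$. It is smooth and satisfies $\db w=\frac12(q_0+u)\bar w$ in the whole plane. By the similarity principle there is a large circle $\Gamma$ free of zeros of $w$, and $\wind(w,\Gamma)\ge0$. This contradicts (\ref{w1}).

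Together with (\ref{K2}) and continuity in $\la$, this proves
\begin{equation}\label{Kinv}
\sup_{\la\in\C}\|(1-K_\la)^{-1}\|<\infty .
\end{equation}

\subsection{The reflection coefficient}
Differentiate (\ref{CGO}) with respect to $\bar\la$ and use (\ref{dG}). Since $\cC\Psi=\cC\Psi^0+G_\la Q_u\cC\Psi$, uniqueness gives
\begin{gather}
\db_\la\Psi=b(\la)\,\cC\Psi,\qquad\eta\neq0,\label{dbl}\\
b(\la)=\frac{R_0(\bar\la)}{2\pi i}\int e^{2i\Re(\la z)}\det\big(n(x,\bar\la),Q_um(z,\la)\big)\,d^2z .\label{bdef}
\end{gather}
By (\ref{rest}), the conjugates of $K_\la$ by translations in $z$ depend smoothly on the translation, with derivatives bounded uniformly in $\la$. With (\ref{Kinv}) we get $\partial_{x,y}^\alpha m=\cO(\eta_*^{-\epsilon})$ on $D$. We can therefore integrate by parts $N$ times in (\ref{bdef}), which gives
\begin{equation}\label{best}
|b(\la)|\le C_{N,\epsilon}\jb\la^{-N}\eta_*^{-\epsilon}|R_0(\la)|\qquad\text{for all }N\text{ and }\epsilon>0 .
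\end{equation}
If $D$ is fixed and $\|u\|_{C^N}$ is small, then $\|K_\la\|\le1/2$, and the constant in (\ref{best}) is $\cO(\|u\|_{C^N})$.

\subsection{Behavior at the real axis}
Define the matrix $X(z,\la)$ by
\[
X\Psi^0(\la)=\Psi(\la),\qquad X\,\cC\Psi^0(\bar\la)=\cC\Psi(\bar\la).
\]
Then
\begin{equation}\label{sym}
X(\bar\la)=\cC X(\la)\cC .
\end{equation}
For $|\eta|\ge1$, $X$ is the quotient of the matrices with columns $m(\la)$, $\cC m(\bar\la)$ and $n(\la)$, $\cC n(\bar\la)$. It is bounded, and by (\ref{K2}) it tends to $I$ as $\la\to\pm i\infty$.

For $|\eta|\le1$, put $T_\la=(1-G_\la Q_u)^{-1}$. Since $\Phi=P+P^\dagger$,
\[
Xe^{-\la y}\Phi(x,0;\la)=T_\la\big(e^{-\la y}\Phi(\cdot,0;\la)\big)+(T_{\bar\la}-T_\la)\big(e^{-\la y}P^\dagger(\cdot,0;\la)\big).
\]
We estimate on $D$ after multiplying by $e^{Ey}$. The first term is bounded and continuous across $\eta=0$. By (\ref{jump}) and (\ref{Kinv}), the second is $\cO(|\eta R_0|)=\cO(|\eta|^{1-\gamma})$. This completes the proof of the following result.

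\begin{prop}\label{direct}
The operator $1-K_\la$ is invertible for all $\la\in\C$. For $\eta\neq0$, the solution of (\ref{CGO}) solves (\ref{Dirac}) with $q=q_0+u$, and it satisfies (\ref{dbl}), (\ref{best}). It has the form $\Psi=X\Psi^0$, where $X$ satisfies (\ref{sym}), is continuous and bounded in $\la\in\C$, and tends to $I$ as $\la\to\pm i\infty$. These bounds are locally uniform in $z$.
\end{prop}

\section{The d-bar problem with hyperbolic weights}\label{in}
Let $X$ satisfy (\ref{sym}) and let $c\in\C$. The row $(c,\bar c)X$ has the form $(A,A^*)$. Equation (\ref{dbl}) for $X\Psi^0$ says that $w=A+sA^*$ satisfies
\[
\db_\la w=g,\qquad g:=\beta\bar w,\qquad\beta=b\,e^{\bar\Theta-\Theta}.
\]
This relation and its starred version are equivalent to $\db A=R(g-sg^*)$. If $A$ has polynomial part $\Pi$ at infinity, we are led to
\begin{equation}\label{A}
A(\la)=\Pi(\la)+\frac1\pi\int\frac{R(g-sg^*)(\mu)}{\la-\mu}\,d^2\mu,
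\end{equation}
that is,
\begin{equation}\label{weq}
w=\Pi+s\Pi^*+\cK w,\qquad\cK w=\cT(\beta\bar w),
\end{equation}
where
\begin{gather*}
\cT g(\la)=\frac1\pi\int\Big(\frac{N_1\,g(\mu)}{\la-\mu}+\frac{N_2\,\overline{g(\mu)}}{\la-\bar\mu}\Big)d^2\mu,\\
N_1=R(\mu)\big(1-s(\la)\overline{s(\bar\mu)}\big),\qquad N_2=\overline{R(\mu)}\big(s(\la)-s(\bar\mu)\big).
\end{gather*}
Note that $\db\cT g=g$ off the real axis.

In this section $s$ is \emph{any} holomorphic function on $\C\setminus\R$ satisfying (\ref{Sch}), and $\beta$ is any measurable function with $|\beta|\le|b|$. All constants are independent of $s$ and $\beta$. For $0<r<1$ let
\[
\Gamma_r^\pm=\{\la;\ |\la\mp i|=r|\la\pm i|\},
\]
and let $S_r$ be the union of the two closed disks bounded by these circles.

\subsection{Estimate of the kernel}
Write $\mu=E'+i\tau$ and $\omega=1-|s|^2$. Let $d$ and $\ell$ be the smaller and the larger of $|\la-\mu|$, $|\la-\bar\mu|$. For $a,a'$ in the unit disk put
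\[
\ch(a,a')=\frac{|1-a\bar a'|}{\sqrt{(1-|a|^2)(1-|a'|^2)}} .
\]
This is the hyperbolic cosine of half the hyperbolic distance, so that $\ch\geq1$ and $\ch(a,a'')\le2\ch(a,a')\ch(a',a'')$. We have
\[
|N_2|\le|N_1|=\frac{\ch(s(\la),s(\bar\mu))}{\ch(s(\mu),s(\bar\mu))}\sqrt{\frac{\omega(\la)}{\omega(\mu)}} .
\]
Let $\mu'$ be the one of $\mu,\bar\mu$ that lies in the half-plane of $\la$. The quotient of the two cosines is at most $2\ch(s(\la),s(\mu'))$. By the Schwarz-Pick lemma this is at most $\ell/\sqrt{|\eta\tau|}$. Hence
\begin{equation}\label{Nest}
|N_1|,\,|N_2|\le\min\Big(2|R(\mu)|,\ \frac\ell{\sqrt{|\eta\tau|}}\sqrt{\frac{\omega(\la)}{\omega(\mu)}}\Big).
\end{equation}

Neither bound suffices alone, and we take a geometric mean. Let $p'=p/(p-1)$, $\theta=1-1/(4p')$ and $\epsilon=(1-\theta)/3$. Let $\mathcal E_s$ be the space of continuous functions on $\C\setminus\R$ with
\[
\|w\|_s=\sup\,(\eta_*/\omega)^{\theta/2}|w|<\infty .
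\]
By (\ref{Sch2}), $\|w\|_s\le C\sup|w|$. From (\ref{Nest}) we get
\begin{equation}\label{Kest}
\|\cK w\|_s\le C\|w\|_s\sup_\la\int\frac{\ell^\theta}d\,\tau_*^{-\theta}|R(\mu)|^{1-\theta}|\beta(\mu)|\,d^2\mu .
\end{equation}
Since $\ell\le d+2|\tau|$ and $d\ge\max(|E-E'|,||\tau|-|\eta||)$,
\[
\frac{\ell^\theta}d\,\tau_*^{-\theta}\le C\jb\mu\,|E-E'|^{\theta-1}\big(|\tau|^{-\theta}+||\tau|-|\eta||^{-\theta}\big).
\]

We integrate first in $E'$. As $\Re R>0$, we have $|R|^{1/2}\le\sqrt2\,\Re R^{1/2}$. Poisson's formula in the half-plane beyond the line $\Im\mu=\tau$, together with (\ref{Sch2}), gives
\[
\int|R(E'+i\tau)|^{1/2}\jb{E'}^{-2}\,dE'\le C .
\]
H\"older's inequality with exponents $2p',2p',p$ and (H2) now yield, for $N$ large,
\[
\int|E-E'|^{\theta-1}|R|^{1-\theta}|R_0|\,\jb{E'}^{-N}dE'\le C
\]
uniformly in $E$ and $\tau$. Use (\ref{best}) and integrate in $\tau$. Since $\theta+2\epsilon<1$, the integral in (\ref{Kest}) stays bounded even if we insert the extra factor $\jb\mu^N\tau_*^{-\epsilon}$, for any $N$.

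Outside $S_r$ we have $\tau_*\jb\mu^{-2}\le C(1-r)$. So if $\cK_r$ denotes the operator with $\beta$ replaced by $1_{S_r}\beta$, then
\begin{equation}\label{tail}
\|\cK\|\le C,\qquad\|\cK-\cK_r\|\le C(1-r)^\epsilon .
\end{equation}
By (\ref{Sch2}), $|R|(\omega/\tau_*)^{\theta/2}\le C|R|^{1-\theta}\tau_*^{-\theta}$. The same computation therefore gives
\begin{equation}\label{mom}
\int\jb\mu^N\tau_*^{-\epsilon}|R|\,|\beta w|\,d^2\mu\le C_N\|w\|_s .
\end{equation}
These estimates also hold with $\beta$ multiplied by a polynomial.

The Cauchy transform is compact from $L^\infty(S_r)$ to $C_0(\C)$. Hence $\cK_r$ is compact on $\mathcal E_s$, and so is $\cK$.

\subsection{Uniqueness}
We begin with a count of zeros. Let $A\not\equiv0$ be holomorphic outside $S_\rho$ with $A(\infty)=0$, and let $v=A+sA^*$. After cancellation of common zeros, $A^*/A$ is holomorphic near $\R\cup\{\infty\}$ and has modulus one on this set. Since $s(i\eta)\to0$ as $|\eta|\to\infty$, $v$ does not vanish identically in either half-plane. If $r>\rho$ and $v\ne0$ on $\Gamma_r^\pm$, we claim that
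\begin{equation}\label{w2}
\wind(v,\Gamma_r^+)+\wind(v,\Gamma_r^-)\le-1 .
\end{equation}
Replace $s$ by $\sigma s$, with $\sigma<1$ so close to $1$ that the two winding numbers do not change. They do not decrease when $r$ increases, because $v$ is holomorphic. For $r$ close to $1$ we have $|\sigma sA^*/A|<1$ on $\Gamma_r^\pm$, so they equal the winding numbers of $A$. The sum of the latter is minus the number of zeros of $A$ between the two circles on the Riemann sphere. One such zero is $\infty$, which proves (\ref{w2}).

Now suppose that $w=\cK w$ with $0\ne w\in\mathcal E_s$. Fix $r_0$ such that $\cK$ has norm at most $1/2$ whenever $\beta$ is restricted to a subset of $\C\setminus S_{r_0}$. For $\rho>r_0$ let $v_\rho$ solve
\[
v_\rho=\cK_{r_0}w+(\cK_\rho-\cK_{r_0})v_\rho .
\]
By (\ref{tail}), $v_\rho\to w$ as $\rho\to1$. Also $v_\rho=A+sA^*$, with $A$ holomorphic outside $S_\rho$ and $A(\infty)=0$. We consider each half-plane separately.

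If $w\not\equiv0$ in the half-plane, choose a circle $\Gamma_{r_1}^\pm$ in it, with $r_1>r_0$, on which $w\neq0$. The winding number of $w$ along it is nonnegative, and so is that of $v_\rho$ for $\rho$ close to $1$. Outside $S_{r_0}$ we have $|\db v_\rho|\le|\beta||v_\rho|$. Hence $v_\rho$ has isolated zeros there, and its winding number along all larger circles is nonnegative. This case occurs for at least one half-plane, and it shows that $A\not\equiv0$ outside $S_\rho$.

If $w\equiv0$ in the half-plane, then $|\db v_\rho|\le|\beta||v_\rho|$ throughout it. Since $v_\rho\not\equiv0$ there, its winding numbers are again nonnegative.

This contradicts (\ref{w2}). So $1-\cK$ is injective, and hence invertible.

\subsection{Uniformity}
Suppose that there are $s_n,\beta_n,w_n$ with $\|w_n\|_{s_n}=1$ and $\|w_n-\cK^{(n)}w_n\|_{s_n}\to0$, where $\cK^{(n)}$ is the corresponding operator. After passing to a subsequence, $s_n\to s$ locally uniformly and $\beta_n\to\beta$ weak-$*$ on each $S_r$. The limits satisfy (\ref{Sch}) and $|\beta|\le|b|$.

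By (\ref{tail}) and the compactness of the Cauchy transform, we may also assume that $w_n\to w$ locally uniformly off the real axis, and then $w=\cK w$ in $\mathcal E_s$. Thus $w=0$, and $\|\cK^{(n)}_rw_n\|_{s_n}\to0$ for each $r$. Now (\ref{tail}) gives $1\le C(1-r)^\epsilon$ for every $r$, which is absurd. Altogether we have shown:

\begin{prop}\label{inverse}
The operator $1-\cK$ is invertible on $\mathcal E_s$, with a uniformly bounded inverse. For every polynomial $\Pi$, equation (\ref{weq}) has a unique solution with $w-\Pi-s\Pi^*\in\mathcal E_s$. The moments $\int\mu^jR(g-sg^*)\,d^2\mu$ are bounded in terms of $j$ and $\Pi$. They are the limits as $r\to1$ of the moments for $1_{S_r}\beta$, uniformly in $s$ and $\beta$.
\end{prop}

\section{Application to the DS II equation}\label{ap}
Let $b$ be the reflection coefficient of $u$. For each $(z,t)$ we apply Proposition \ref{inverse} with $s=s(x,t,\cdot)$, $\beta=be^{\bar\Theta-\Theta}$ and $\Pi=c$. The matrix $X(z,t,\la)$ is defined by $(c,\bar c)X=(A,A^*)$ for $c=1,i$. Put
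\[
X_1=\frac1\pi\int\db_\la X\,d^2\la,\qquad\xi=(X_1)_{11},
\]
and
\begin{equation}\label{rec}
Q=Q_0+i[X_1,\sigma_3],\qquad V=V_0+4\Im(\kappa\partial\xi).
\end{equation}
The matrix $X_1$ is bounded on $\C\times\R$ and commutes with $\cC$. The first formula means $q=q_0-2i(X_1)_{12}$.

\subsection{The equation}
We use the dressing argument of Zakharov and Manakov \cite{ZM}. First replace $b$ by $1_{S_r}b$. Then (\ref{weq}) is an invertible equation in $C(S_r)$ that depends smoothly on $(z,t)$. So $X$ is smooth in $(z,t)$, and $X=I+X_1/\la+X_2/\la^2+\cdots$ near $\la=\infty$.

Call a matrix $Y$ \emph{admissible} if it is continuous in $\la$, holomorphic outside $S_r$ and of polynomial growth, satisfies (\ref{sym}), and if $Y\Psi^0$ satisfies (\ref{dbl}). By Proposition \ref{inverse}, an admissible matrix vanishes if its polynomial part does. More generally, each of its Laurent coefficients is bounded in terms of the polynomial part, uniformly in $r,z,t$.

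The derivatives $\partial_x,\partial_y,\partial_t$ of $Y\Psi^0$ correspond to the matrices
\begin{equation}\label{nab}
Y_x+YU,\qquad Y_y-\la Y,\qquad Y_t+Y(\kappa_1W+2\kappa_2\la^2).
\end{equation}
These are admissible, because $b$ does not depend on $(z,t)$. Admissibility is also preserved under left multiplication by a $\la$-independent matrix that commutes with $\cC$.

Let $\mathcal L=-i\sigma_3\partial_y+Q$. Then $(\partial_x-\mathcal L)X\Psi^0$ corresponds to an admissible matrix whose polynomial part vanishes by (\ref{rec}). Hence
\begin{equation}\label{Xx}
X_x+i\sigma_3X_y+i\la[X,\sigma_3]+XQ_0-QX=0 .
\end{equation}
The $(1,1)$ entry of the coefficient of $1/\la$ gives
\begin{equation}\label{xi}
\db\xi=-\tfrac i4\big(|q|^2-|q_0|^2\big).
\end{equation}
With (\ref{rec}), this implies the second equation in (\ref{DS}).

Next let $\mathcal M=\partial_t-2\kappa_1\mathcal L\partial_y-2\kappa_2\partial_y^2-B$. Using (\ref{Xx}), we find that $\mathcal MX\Psi^0$ corresponds to
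\[
2\la\big(\kappa_1(X_x-i\sigma_3X_y)+2\kappa_2X_y\big)+\kappa_1XW_0-BX+\cO(1/\la).
\]
So $\mathcal MX\Psi^0=0$ if we choose
\[
B=\kappa_1W_0+2\kappa_1(\partial_x-i\sigma_3\partial_y)X_1+4\kappa_2\partial_yX_1 .
\]
This matrix commutes with $\cC$. By (\ref{rec}) and (\ref{xi}),
\[
B_{12}=\kappa_1(iq_x+q_y)+2i\kappa_2q_y,\qquad\Im B_{11}=V .
\]
The commutator $[\partial_x-\mathcal L,\mathcal M]$ is a first order operator in $y$ alone. It annihilates $X\Psi^0(\la)$ and $X\cC\Psi^0(\bar\la)$. Letting $\la\to i\infty$, we see that both of its coefficients vanish. The coefficient of order zero is
\[
Q_t-B_x-i\sigma_3B_y+[Q,B]+2\kappa_1(i\sigma_3Q_{yy}-QQ_y)-2\kappa_2Q_{yy}.
\]
Its $(1,2)$ entry is $q_t-i\Box q-2iVq$, so the first equation in (\ref{DS}) holds as well.

We now remove the cutoff. Let $\partial^\alpha$ be a derivative in $(x,y,t)$. By (\ref{nab}), $\partial^\alpha(X\Psi^0)$ corresponds to $\partial^\alpha X$ plus lower order derivatives of $X$ multiplied by polynomials in $\la$. For $\alpha\ne0$ we have $\partial^\alpha X=\cO(1/\la)$, so the polynomial part involves only the lower order derivatives. Induction on $|\alpha|$ shows that all $\partial^\alpha X_j$ are bounded on $\C\times[-T,T]$, uniformly in $r$. If all derivatives of $q_0$ are bounded on $\R^2$, the bounds are independent of $T$.

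By Proposition \ref{inverse}, $X_1$ converges uniformly as $r\to1$. Hence (\ref{DS}), (\ref{xi}) and the bounds on the derivatives of $X_1$ hold for $b$ itself.

\subsection{The initial value}
Let $X$ be for a moment the matrix of Proposition \ref{direct}, and let $(A,A^*)=(c,\bar c)X$. The function $w=A+sA^*$ is bounded, so it lies in $\mathcal E_s$. Off the real axis $\db A=R(g-sg^*)$, and the right hand side is integrable by (\ref{mom}). Since $A$ is continuous, this equation holds on all of $\C$ in the sense of distributions.

The difference between $A$ and the integral in (\ref{A}) is entire and tempered, hence a polynomial. It tends to $c$ along the imaginary axis, so it equals $c$. By uniqueness, the two matrices $X$ agree at $t=0$.

Consequently (\ref{Xx}) holds at $t=0$ with $Q_0+Q_u$ in place of $Q$. As $\la\to i\infty$, we have $\la(X-I)\to X_1$ boundedly. Passing to the limit in the sense of distributions in $z$, we get $Q_u=i[X_1,\sigma_3]$. Thus $q(\cdot,0)=q_0(\cdot,0)+u$.

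\subsection{Sobolev regularity and uniqueness}
The difference $v=q-q_0$ satisfies
\[
iv_t+\Box v+2Vv+2(V-V_0)q_0=0 .
\]
Let $\chi_L=\chi(z/L)$, where $\chi\in C_0^\infty$ equals $1$ near $0$ and $L\geq1$. A bounded function multiplied by a derivative of $\chi_L$ is $\cO(1)$ in $L^2$, uniformly in $L$. We apply the identity $\|\partial F\|_{L^2}=\|\db F\|_{L^2}$ to $F=\chi_L\partial^\alpha\xi$, where $\partial^\alpha$ is now a spatial derivative. By (\ref{rec}) and (\ref{xi}),
\[
\|\chi_L\partial^\alpha(V-V_0)\|_{L^2}\le C+C\sum_{\alpha'\le\alpha}\|\chi_L\partial^{\alpha'}v\|_{L^2},\qquad|t|\le T.
\]
Also $[\Box,\chi_L]\partial^\alpha v=\cO(1)$ in $L^2$. Hence $e(t)=\sum_{|\alpha|\le m}\|\chi_L\partial^\alpha v\|_{L^2}^2$ satisfies $|e'|\le C(e+1)$, with $C$ independent of $L$. Letting $L\to\infty$, we see that $v$ and $V-V_0$ are locally bounded in time with values in every $H^m$. By the equation they are also continuous.

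If $(\tilde q,\widetilde V)$ is another solution with $\tilde q-q_0\in C_tH^2$ and $\widetilde V-V_0\in C_tL^2$, then $\|V-\widetilde V\|_{L^2}\le C\|q-\tilde q\|_{L^2}$. The $L^2$ energy estimate and Gronwall's lemma give $\tilde q=q$.

\subsection{Decay}
The entries of $X_1$ are linear combinations of the integrals
\[
\int R(g-sg^*)\,d^2\mu,\qquad g=be^{\bar\Theta-\Theta}\bar w,\quad\|w\|_s\le C .
\]
By (\ref{mom}), the contribution from outside $S_r$ is $\cO((1-r)^\epsilon)$, uniformly in $(z,t)$. On $S_r$, the functions $s$, $R$ and $w$ stay in a compact subset of $C(S_r)$. For $w$ this holds because $w$ and $\db w$ are uniformly bounded on a neighborhood of $S_r$. By Proposition \ref{weyl}, the contribution from $S_r$ tends to $0$ as $|z|+|t|\to\infty$. Hence so does $X_1$. If the derivatives of $X_1$ are globally bounded, they tend to $0$ by interpolation.

Finally, the bounds (\ref{tail}) and (\ref{mom}) are linear in the constant of (\ref{best}), and the bound on $X_1$ uses only one value of $N$. For small $\|u\|_{C^N}$ we thus get $\|\cK\|\le1/2$ and $X_1=\cO(\|u\|_{C^N})$. We have proved the main result of the paper.

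\begin{theo}\label{stab}
Let $q_0$ be a solution of (\ref{NLS}) satisfying {\rm(H1)} and {\rm(H2)}, and let $u\in C_0^\infty(\C)$.
\begin{enumerate}
\item Equation (\ref{DS}) has a global solution with $q(\cdot,0)=q_0(\cdot,0)+u$ and $q-q_0,\ V-V_0\in C(\R;H^m(\C))$ for all $m$. It is unique among the solutions with $q-q_0\in C_tH^2$ and $V-V_0\in C_tL^2$.
\item The function $q$ is bounded, and
\[
q(z,t)-q_0(x,t)\longrightarrow0,\qquad|z|+|t|\to\infty .
\]
If all derivatives of $q_0$ are bounded, the same holds for $V-V_0$ and for all derivatives of both differences.
\item There is $N$ such that, for $u$ supported in a fixed disk and small in $C^N$,
\[
\sup_{z,t}|q(z,t)-q_0(x,t)|\le C\|u\|_{C^N}.
\]
\end{enumerate}
\end{theo}

\section{The case of step-like and periodic backgrounds}\label{exs}

\subsection{Steps}
Let $q_0(\cdot,0)$ be smooth, with
\begin{equation}\label{step}
q_0(x,0)=A_\pm e^{i(k_\pm x+\varphi_\pm)}\quad\text{for }\pm x\ge L,
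\end{equation}
where $A_\pm\ge0$ and $k_\pm,\varphi_\pm\in\R$. For $\pm\eta>0$, the value $s(\pm L,0,\la)$ is a root of a quadratic equation. For large $\la$ it is holomorphic at infinity, and its expansion is the formal solution of (\ref{Ric}). Integrating (\ref{contr}) from $x=\pm L$ to $x=0$, we get
\begin{equation}\label{s0}
s_0(\la)=s_m(0,\la)+\cO(|\la|^{-m}),
\end{equation}
uniformly up to the real axis from both sides. So $R_0$ is bounded for large $|\la|$.

Near a real point $E_0$, and in each half-plane, $R_0$ is a meromorphic function of $(\la-E_0)^{1/2}$. Since $|R_0|\le C/\eta_*$, it is $\cO(|\la-E_0|^{-1/2})$ unless it contains a term $c/(\la-E_0)$. Such a term is an atom of the spectral measure, that is, an eigenvalue. Hence (H2) holds for every $p\in\,]1,2[$ if (\ref{ZS}) has no eigenvalue.

For (H1), subtract from $q_0$ a smooth interpolation between the two plane wave solutions. The remainder solves an equation that is locally well posed in every $H^m(\R)$, and the solution continues as long as $q_0$ stays bounded. So it suffices to bound $|q_0|$ a priori. We do this with a trace formula of the type introduced by Gesztesy and Simon \cite{GS}.

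In the upper half-plane, $\Xi=\log\frac{1+ss^*}{1-ss^*}$ satisfies $|\Im\Xi|<\pi/2$, and $\la^2\Xi\to|q_0(x,t)|^2/2$ as $\la\to i\infty$. For large real $E$, let $\delta(E)$ be the hyperbolic distance between $a=s(E+i0)$ and $a'=s(E-i0)$. It does not depend on $(x,t)$, since for real $\la$ the Lax pair acts by isometries of the disk. By (\ref{s0}), $\delta(E)=\cO(|E|^{-3})$. Moreover
\[
|\tan\Im\Xi(E+i0)|=\frac{2|\Im(a\bar a')|}{1-|aa'|^2}\le2\sinh\frac{\delta(E)}2 .
\]
So $|\Im\Xi(E+i0)|\le C\jb E^{-3}$, uniformly in $(x,t)$. Expanding the representation $\Xi(\la)=\pi^{-1}\int\Im\Xi(E+i0)(E-\la)^{-1}dE$ at $i\infty$ gives
\[
|q_0(x,t)|^2=-\frac2\pi\int E\,\Im\Xi(E+i0)\,dE\le C .
\]

Finally we look at the eigenvalues. An eigenvalue $E$ must satisfy $|E-k_\pm/2|<A_\pm$ for both signs, since otherwise (\ref{ZS}) has no decaying solution at one end. There is none if these two intervals are disjoint or one of them is empty. Suppose next that $k_\pm=0$ and $\Re q_0(\cdot,0)\ge A_0:=\min(A_-,A_+)$. For an eigenfunction, integration of
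\[
(f_1\bar f_2)_x=2iEf_1\bar f_2+q_0(|f_1|^2+|f_2|^2)
\]
gives $\int\Re q_0\,|f|^2\le|E|\int|f|^2$. Thus $|E|\ge A_0$, and again there is no eigenvalue.

\subsection{Periodic waves}
Let $q_0(\cdot,0)$ be smooth and periodic with period $L$. The conservation laws of (\ref{NLS}) give a global solution with all derivatives bounded. Let $\mathsf M=\Phi(L,0;\la)$ and $\mathsf D=\operatorname{tr}\mathsf M$. Then
\[
2R_0-1=\pm\frac{\mathsf M_{11}-\mathsf M_{22}}{\sqrt{\mathsf D^2-4}} .
\]
We use the standard Floquet theory of (\ref{ZS}), see \cite{GK}. The zeros of $\mathsf D^2-4$ are real and form pairs $E_n^-\le E_n^+$, with $E_n^\pm=n\pi/L+o(1)$. In the strip $|\eta|\le1$, near the $n$th pair, $|\mathsf D^2-4|\asymp|\la-E_n^-||\la-E_n^+|$ uniformly in $n$.

The numerator $\mathsf M_{11}-\mathsf M_{22}$ has a bounded derivative in the strip. On the real axis it equals $2i\Im\mathsf M_{11}$, which has opposite signs on consecutive bands, so it vanishes in $[E_n^-,E_n^+]$. Near the $n$th pair we therefore have
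\[
|R_0(\la)|\le C\big(1+|\la-E_n^-|^{-1/2}+|\la-E_n^+|^{-1/2}\big),
\]
and (H2) holds for every $p\in\,]1,2[$. A Galilean boost translates $\la$ by a real constant and preserves both assumptions. This gives:

\begin{prop}\label{ex}
Assumptions {\rm(H1)} and {\rm(H2)}, and hence the conclusions of Theorem \ref{stab}, hold for the solution of (\ref{NLS}) in each of the following cases.
\begin{enumerate}
\item The initial value is smooth, has the form (\ref{step}), and (\ref{ZS}) has no eigenvalue. This includes every smooth monotone step between two constants $A_\pm\ge0$.
\item The initial value is smooth and periodic, up to a factor $e^{ikx}$ with $k\in\R$. This includes all plane waves and cnoidal waves, as well as periodic waves with infinitely many gaps.
\end{enumerate}
\end{prop}

\end{document}
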